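\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\eps}{\varepsilon}
\newcommand{\n}{\mathbf n}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\Sep}{\mathrm{Sep}}
\newcommand{\Piv}{\mathrm{Piv}}
\newcommand{\Bl}{\mathrm{Bl}}
\newcommand{\tin}{\text{ in }}

\title{Near-critical first-passage percolation and scaling relations\\ on the cubic lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

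\begin{document}
\maketitle

\begin{abstract}
Consider first-passage percolation on $\Z^3$ in which each bond has passage time $0$ with probability $p$ and $1$ otherwise. Let $\pi$ and $\pi_2$ be the critical one-arm and two-arm probabilities, and let $L$ be the scale at which $|p-p_c|L^3\pi_2(L)$ reaches one. We prove that, as $p\uparrow p_c$, the time constant is of order $1/L$, the correlation length is of order $L$, and the susceptibility is of order $L^3\pi(L)^2$. As $p\downarrow p_c$, the density of the infinite cluster is of order $\pi(L)$. These scaling relations, due in the plane to Chayes, Chayes and Durrett and to Kesten, thus hold in three dimensions. They include the hyperscaling relation $3\nu=2\beta+\gamma$, in a form which does not assume that exponents exist. The proof uses the critical estimates of Guo, Li and Zeng, an inequality of Feng, and a separation lemma for pairs of clusters which needs no planarity.
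\end{abstract}

\noindent\textbf{Keywords:} first-passage percolation; near-critical percolation; time constant; scaling relations.\\
\textbf{AMS MSC:} 60K35; 82B43.

\section{Introduction}

First-passage percolation (FPP) goes back to Hammersley and Welsh \cite{HW}; see \cite{ADH} for a survey. This paper concerns the Bernoulli bond model on $\Z^3$. The bonds carry independent passage times $t(e)$ with
\[
P_p(t(e)=0)=p,\qquad P_p(t(e)=1)=1-p .
\]
Bonds of time zero are called open, and they form Bernoulli percolation. Let $T(A,B)$ be the least total time of a path from $A$ to $B$, and put
\[
a_{0,n}:=T(0,ne_1),\qquad b_{0,n}:=T(0,\{x:x_1\ge n\}).
\]
Both $a_{0,n}/n$ and $b_{0,n}/n$ converge in $L^1$ to the \textbf{time constant} $\mu(p)$, which is positive exactly when $p<p_c$ \cite{K86}. We ask how $\mu(p)$ vanishes at $p_c$.

In the plane the transition is well understood. Chayes, Chayes and Durrett \cite{CCD} showed that the critical passage time has order $\log n$, and that $\mu(p)$ is comparable to the inverse correlation length. Kesten and Zhang \cite{KZ} proved a central limit theorem at $p_c$. On the triangular lattice, Yao proved a law of large numbers at $p_c$ \cite{Y14} and analysed the near-critical regime \cite{Y19}. The correlation length itself is determined by Kesten's scaling relations \cite{K87,N}, which express near-critical quantities through critical arm probabilities. All this work rests on planar duality.

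Much less was known in three dimensions. The estimates of Chayes \cite{Ch} for FPP lose subpolynomial factors. Hyperscaling was available as a one-sided inequality \cite{CC,Ta} or under unproved postulates \cite{BCKS1,BCKS2}. The critical point itself has recently become accessible. The inequality proposed by Kozma and Nitzan \cite{KN} was proved in 2026, Feng \cite{F} obtained polynomial decay of the one-arm probability, and Guo, Li and Zeng \cite{GLZ} obtained quasi-multiplicativity and the scaling relations among the one-arm, two-point and cluster-size distributions at $p=p_c$. Here we develop the theory for $p\neq p_c$.

Let $|\cdot|$ be the Euclidean norm. For $z\in\mathbb R^3$ let $B(z,r)$ be the set of sites within distance $r$ of $z$, and let $B(r):=B(0,r)$. For a bond $e$, the ball $B(e,r)$ is centered at the midpoint of $e$. Let $\cA(e,r)$ be the event that, when $e$ is removed, both ends of $e$ are connected to $B(e,r)^c$, but they are not connected to each other in $B(e,r)$. Define
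\[
\pi_p(r):=P_p(0\lr B(r)^c),\qquad \pi(r):=\pi_{p_c}(r),\qquad \pi_2(r):=P_{p_c}(\cA(e,r)),
\]
\[
L(p):=\min\{n\ge1:\ |p-p_c|\,n^3\pi_2(n)\ge1\}.
\]
We will see that $L(p)$ is finite for $p\ne p_c$. As usual,
\[
\theta(p):=P_p(0\lr\infty),\quad \chi(p):=\sum_xP_p(0\lr x),\quad \xi(p)^{-1}:=-\lim_{n\to\infty}\frac1n\log P_p(0\lr ne_1).
\]
Put $\eps_0:=p_c/2$. The notation $f\asymp g$ means that $f/g$ is bounded away from $0$ and $\infty$.

\begin{theorem}\label{th1}
For Bernoulli FPP on $\Z^3$, uniformly in $p_c-\eps_0\le p<p_c$,
\[
\mu(p)\asymp\frac1{\xi(p)}\asymp\frac1{L(p)} .
\]
Moreover, uniformly in $n\ge1$ and $0<|p-p_c|\le\eps_0$,
\[
E_pb_{0,n}\asymp
\begin{cases}\log(1+n)+n/L(p),&p<p_c,\\ \log(1+\min\{n,L(p)\}),&p>p_c.\end{cases}
\]
\end{theorem}

\begin{theorem}\label{th2}
For bond percolation on $\Z^3$, uniformly in $0<\eps\le\eps_0$ and with $L:=L(p_c\pm\eps)$,
\[
\xi(p_c-\eps)\asymp L,\qquad \chi(p_c-\eps)\asymp L^3\pi(L)^2,\qquad \theta(p_c+\eps)\asymp\pi(L).
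\]
In addition, $\pi_p(r)\asymp\pi(r)$ and $P_p(\cA(e,r))\asymp\pi_2(r)$ for $|p-p_c|\le\eps$ and $1\le r\le L$.
\end{theorem}

\begin{remark}
Eliminating $L$ gives
\[
\chi(p_c-\eps)\asymp\xi(p_c-\eps)^3\,\theta(p_c+\eps)^2\asymp\mu(p_c-\eps)^{-3}\,\theta(p_c+\eps)^2 .
\]
So if two of the exponents $\beta,\gamma,\nu$ exist, then so does the third, $3\nu=2\beta+\gamma$, and $\mu(p_c-\eps)=\eps^{\nu+o(1)}$. If $\pi(n)=n^{-\rho+o(1)}$ and $\pi_2(n)=n^{-\rho_2+o(1)}$, then all three exist and
\[
\nu=\frac1{3-\rho_2},\qquad\beta=\rho\nu,\qquad\gamma=(3-2\rho)\nu .
\]
\end{remark}

\begin{remark}
Two recent preprints enter as black boxes, namely Theorems \ref{GLZ} and \ref{Feng} below. The proof of the first quotes an annulus estimate from a companion paper of its authors. We use it only at $p=p_c$. We do not prove that the exponents exist, and we do not treat the finite clusters for $p>p_c$.
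\end{remark}

\noindent\emph{Idea of the proof.} The main step (Proposition \ref{box}) says that, when a ball of radius $r$ is pivotal for a connection, about $r^3\pi_2(r)$ nearby bonds are pivotal on average, whatever happens far away. For this we must steer two disjoint clusters apart and then glue them to two other clusters. We move one cluster at a time. We first keep the second cluster out of a corridor, then condition on that cluster, and apply Feng's inequality in its complement. To find room for the corridors we iterate over thinner and thinner layers, in the spirit of Lawler's separation lemma \cite{La}.

The main step is used twice. With Kesten's interpolation \cite{K87,N}, it shows that the model looks critical below $L$. With the OSSS inequality applied to blocks of side $L$, it yields a renormalized form of Menshikov's differential inequality \cite{M,DRT}, which shows that the model is off-critical above $L$.

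\medskip
The letters $c,C$ stand for positive finite constants whose values may vary. The constants $K_i$, $c_0$, $c_1$ and $r_0$ are absolute. We use the Harris and BK inequalities and Russo's formula as in \cite{G}.

\section{Preliminary results}

We start with the three results that we quote.

\begin{theorem}[{\cite[Theorem 1.1]{GLZ}}]\label{GLZ}
There are $0<\kappa\le a<1$ and $K_0<\infty$ such that, for $1\le r\le R$ and $x\in\Z^3$,
\begin{gather}
c(r/R)^a\le\pi(R)/\pi(r)\le C(r/R)^\kappa,\label{arm}\\
P_{p_c}\big(0\lr x\tin B(K_0|x|)\big)\ge c\,\pi(|x|)^2.\label{two}
\end{gather}
\end{theorem}

This is stated in \cite{GLZ} for cubes. By \eqref{arm}, passing to balls changes only constants. Fix $K_1\ge\max\{K_0,3\}$ such that, for $x\neq0$, $\pi((K_1-1)|x|)^2$ is at most a quarter of the right side of \eqref{two}. Put $K_2:=20K_1+10$.

\begin{theorem}[{\cite[Theorem 2]{F}}]\label{Feng}
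Let the bonds of a finite graph be open independently, with arbitrary probabilities. Let $o$ be a vertex and $A,T$ be vertex sets with $o\notin A$ and $P(o\lr A)>0$. Then
\[
P(o\nlr T\mid o\lr A)\le\max_\gamma P(\gamma\nlr T)^{1/3},
\]
where $\gamma$ runs over the vertex sets of the self-avoiding paths from $o$ to $A$, open or not.
\end{theorem}

Contracting a set $O$ disjoint from $A$ to one vertex, we deduce
\begin{equation}\label{feng}
P(O\lr T)\ge\tfrac13P(O\lr A)\min_{\gamma:O\to A}P(\gamma\lr T).
\end{equation}

The third result is the two-function OSSS inequality \cite{OSSS}. Divide finitely many independent bonds into blocks. Suppose a randomized algorithm decides an event $F'$ by revealing blocks one at a time, and reveals block $x$ with probability $\delta_x$. Then, for every event $F$,
\begin{equation}\label{osss}
\mathrm{Cov}(\mathbf 1_F,\mathbf 1_{F'})\le\sum_x\delta_x\,P(\text{resampling block $x$ changes }\mathbf 1_F).
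\end{equation}

A bond $e$ is \textbf{inside} a set $V$, written $e\subset V$, if both its ends lie in $V$. The \textbf{blocking event}
\[
\Bl(z,t):=\{B(z,t)\nlr B(z,2t)^c\}
\]
depends only on bonds which have an end in $B(z,2t)$ and are not inside $B(z,t)$. Suppose that $F$ depends only on a set $E$ of bonds, that $N$ and $H$ are decreasing, and that $H$ does not depend on $E$. Conditioning on $E$ and using the Harris inequality gives
\begin{equation}\label{seal}
P(F\cap N\cap H)\ge P(F\cap N)P(H).
\end{equation}

For $0\le\eps\le\eps_0$, let $\cM_\eps$ be the class of product measures whose bond parameters all lie in $[p_c-\eps,p_c+\eps]$. We call $(\eps,n)$ \textbf{$A$-regular} if
\begin{align}
\pi_{p_c+\eps}(r)&\le A\pi(r)&&\text{for }r\le n,\tag{R1}\label{R1}\\
P_{p_c-\eps}\big(0\lr x\tin B(K_1|x|)\big)&\ge A^{-1}\pi(|x|)^2&&\text{for }|x|\le n.\tag{R2}\label{R2}
\end{align}
By Theorem \ref{GLZ}, $(0,n)$ is regular for all $n$, with an absolute constant. Below, $P\in\cM_\eps$, and $c,C$ may depend on $A$. Parameters are bounded away from $0$ and $1$, so estimates at bounded scales hold by finite energy.

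A \textbf{$(z,t)$-set} is a connected subset of $B(z,10t)$ of diameter at least $t/2$. The second-moment argument in the next lemma is taken from \cite{F,GLZ}.

\begin{lemma}\label{glue}
Let $(\eps,n)$ be $A$-regular and $10\le t\le n/20$. Let $S,S'$ be $(z,t)$-sets and $y\in B(z,10t)$.
\begin{enumerate}
\item[(a)] For all $T\subset U\subset\Z^3$,
\[
P(S\lr T\tin U)\ge c\min\Big\{1,\ \min_{w\in S}P(w\lr T\tin U)/\pi(t)\Big\}.
\]
\item[(b)] $P(y\lr S\tin B(z,K_2t))\ge c\pi(t)$ and $P(S\lr S'\tin B(z,K_2t))\ge c$.
\item[(c)] Consider a finite subgraph containing all bonds inside $B(z,K_2t)$; the other parameters may be arbitrary. Let $O,O'$ be disjoint from $B(z,2t)$, and put $h(O):=P(O\lr B(z,t))$. Then
\[
P(O\lr y)\ge c\pi(t)h(O),\qquad P(O\lr S)\ge c\,h(O),\qquad P(O\lr O')\ge c\,h(O)h(O').
\]
\item[(d)] For $s\ge2t$ and $|p-p_c|\le\eps$, we have $P_p(B(t)\lr B(s)^c)\le C\pi_p(s)/\pi(t)$. For $2t\le s\le n$,
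\[
P(B(z,t)\lr B(z,s)^c)\le C(t/s)^\kappa,\qquad P(\Bl(z,t))\ge c .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Some coordinate takes $m=\lceil t/4\rceil$ consecutive values on $S$. So $S$ contains $w_1,\dots,w_m$ with $|w_i-w_j|\ge|i-j|$. Let $Y$ count those which are connected to $T$ in $U$.

Suppose $w_i\ne w_j$ both are. Follow an open path from $w_j$ until it reaches $T$ or meets a given simple open path from $w_i$ to $T$. Either the two connections occur disjointly, or one of them occurs disjointly from an arm of length greater than $|i-j|/3$ at the other point. Since $a<1$, \eqref{arm} gives $1+\sum_{k\le m}\pi(k/3)\le Ct\pi(t)$. By the BK inequality and \eqref{R1},
\[
EY^2\le(EY)^2+Ct\pi(t)EY .
\]
Now use $P(Y>0)\ge(EY)^2/EY^2$.

(b) Apply (a) with $T=\{y\}$ and use \eqref{R2}. Then apply (a) to $S'$ with $T=S$.

(c) Every path from $O$ to $B(z,t)$ contains a $(z,t)$-set. The first two bounds therefore follow from \eqref{feng} and (b). The third follows from \eqref{feng} with source $O'$ and the second bound.

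(d) The first bound is (c) with $O=B(s)^c$ and $y=0$. The second follows from the first, \eqref{R1} and \eqref{arm}. For the third, cover $B(z,t)$ by boundedly many balls of radius $t/K$. If $K$ is large, each is connected to distance $t/2$ with probability at most $1/2$, and the Harris inequality applies.
\end{proof}

A \textbf{chain} is a sequence of balls $B_k=B(z_k,t_k)$, $0\le k\le m$, with
\[
t_k\ge10,\qquad |z_{k+1}-z_k|\le t_k,\qquad t_k/2\le t_{k+1}\le2t_k .
\]
Then $B_{k+1}$ contains a $(z_k,t_k)$-set. By Lemma \ref{glue}(c), if $O$ avoids all the balls $B(z_k,2t_k)$,
\begin{equation}\label{chain}
P(O\lr B_m)\ge c^mP(O\lr B_0)
\end{equation}
in any finite subgraph containing the bonds inside the balls $B(z_k,K_2t_k)$.

\begin{lemma}\label{double}
If $(\eps,n)$ is $A$-regular, then $(\eps,2n)$ is $A_1$-regular, with $A_1$ depending only on $A$.
\end{lemma}

\begin{proof}
\eqref{R1} extends by monotonicity and \eqref{arm}. For \eqref{R2} we may assume $t:=n/(10K_2)\ge10$. Let $n<|x|\le2n$. Take a chain of boundedly many balls of radius $t$ along the segment $[0,x]$, starting at distance $3t$ from $0$ and ending at $x$. Work in $B(3n)\subset B(K_1|x|)$. Lemma \ref{glue}(b), then \eqref{chain}, then Lemma \ref{glue}(c) give $P(0\lr x)\ge c\pi(t)^2$.
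\end{proof}

So, when $(\eps,r)$ is regular, we may use Lemma \ref{glue} at all scales up to any fixed multiple of $r$. \emph{From here through Proposition \ref{box} we assume that $(\eps,r)$ is $A$-regular}, and all radii are at most a fixed multiple of $r$.

We turn to pairs of clusters. Let $G$ be a finite subgraph of $\Z^3$, let $O_1,O_2$ be disjoint sets of sites, and let $\cC_i$ be the union of the open clusters of $O_i$ in $G$. Put
\[
N:=\{O_1\nlr O_2\tin G\}.
\]
A chain \textbf{fits} in a set $\Omega$ if $B(z_k,2K_2t_k)\subset\Omega$ for all $k$.

\begin{lemma}\label{corridor}
Let $D_1,D_2$ be sets of sites. Let $F_2$ be an intersection of events of the form $\{O\lr V\tin D\}$ with $O\subset O_2$ and $D\subset D_2$. Let $\Omega\subset D_1$ be disjoint from $O_1\cup O_2\cup D_2$, with all bonds inside $\Omega$ belonging to $G$. If a chain $B_0,\dots,B_m$ fits in $\Omega$, then
\[
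P(F'\cap F_2\cap N)\ge c^{m+1}\lambda\,P(F\cap F_2\cap N)
\]
in each of the following cases, where $O,O'\subset O_1$:
\begin{enumerate}
\item[(i)] $F=\{O\lr B_0\tin D_1\}$, $F'=\{O\lr B_m\tin D_1\}$ and $\lambda=1$;
\item[(ii)] $F$ is as in (i), $F'=\{O\lr y\tin D_1\}$ with $y\in B_m$, and $\lambda=\pi(t_m)$;
\item[(iii)] $F=\{O\lr B_0\tin D'\}\cap\{O'\lr B_m\tin D''\}$ with disjoint $D',D''\subset D_1$, $F'=\{O\lr O'\tin D_1\}$ and $\lambda=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U:=\bigcup_kB(z_k,K_2t_k)$. Condition on $\cC_1$ together with its open bonds. This determines $F$ and $N$. On $N$, the bonds of $G\setminus\cC_1$ keep their product law and determine $\cC_2$ and $F_2$.

In $G\setminus\cC_1$, all the events $\Bl(z_k,K_2t_k)$ occur with probability at least $c^{m+1}$. They depend on bonds with an end in $\Omega$, so they are independent of $F_2$. They imply $\cC_2\cap U=\emptyset$. Hence
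\[
P(F\cap F_2\cap N,\ \cC_2\cap U=\emptyset)\ge c^{m+1}P(F\cap F_2\cap N).
\]

Now condition on $\cC_2$ together with its open bonds instead. This determines $F_2$, $N$ and $\{\cC_2\cap U=\emptyset\}$. When these events occur, the bonds of $G\setminus\cC_2$ keep their product law and include all bonds inside $U$. Apply \eqref{chain} and Lemma \ref{glue}(c) in the graph induced by $D_1\setminus\cC_2$. In case (iii), use also that the two parts of $F$ are independent. We get $P(F'\mid\cC_2)\ge c^{m+1}\lambda P(F\mid\cC_2)$, and the lemma follows.
\end{proof}

In the next lemma and its corollary, the origin of $\mathbb R^3$ is placed at the midpoint of a bond $e$. Let $Q:=B(8r)\setminus B(r/4)$, and assume that $G$ contains all bonds inside $Q$. We treat two cases together, with $0\le s\le r$:
\begin{align*}
&\text{inner sources:}&&O_1\cup O_2\subset B(r/4),&&V_s:=B(2r-s)^c,&&b:=6;\\
&\text{outer sources:}&&O_1\cup O_2\subset B(8r)^c,&&V_s:=B(r+s),&&b:=1/2 .
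\end{align*}
Thus $V_s$ grows towards the sources as $s$ increases. Put
\[
X(s):=P(O_1\lr V_s,\ O_2\lr V_s,\ N).
\]
Let $c_0:=1/200$ and $c_1:=c_0/(400K_2)$. Let $r_0$ be a large absolute constant, in particular $r_0\ge10/c_1$. For a unit vector $\n$, let $\n_1:=\n$, $\n_2:=-\n$ and $H_i:=\{x:x\cdot\n_i>0\}$. Define
\[
\Sep(\n):=N\cap\bigcap_{i=1,2}\big\{O_i\lr B(br\n_i,c_1r)\tin V_0^c\cup(H_i\cap Q)\big\}.
\]

\begin{lemma}\label{sep}
For every $M\ge1$ there is $C_M$ such that, in both cases and for $r\ge r_0$,
\[
X(0)\le C_M\max_\n P(\Sep(\n))+C_Mr^{-M}X(r).
\]
\end{lemma}

\begin{proof}
Write $S:=\max_\n P(\Sep(\n))$ and $s_j:=(1-2^{-j})r$. Let $\sigma\in(0,1/4)$ be a small constant, to be chosen below. Fix $j$ and put
\[
V:=V_{s_j},\qquad w:=s_{j+1}-s_j,\qquad \eta:=\sigma w,\qquad t:=c_0\eta/(2K_2).
\]
Assume $t\ge10$. Let $\rho\in[r,2r]$ be the radius of the sphere bounding $V$.

On the event defining $X(s_j)$, choose a site $y_i\in V$ which ends an open path from $O_i$ having no other site in $V$. Make this choice as a function of $\cC_i$ and its open bonds. Call the configuration \emph{separated} if $\cC_2\cap B(y_1,\eta)=\emptyset$ and $\cC_1\cap B(y_2,\eta)=\emptyset$.

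\emph{Configurations that are not separated.} Condition on $\cC_1$. To reach $B(y_1,\eta)$ in $G\setminus\cC_1$, the cluster of $O_2$ must reach $B(y_1,w)\subset V_{s_{j+1}}$. There must also be an open path inside $B(y_1,w)$ from $B(y_1,\eta)$ to $B(y_1,w-1)^c$. These two events are independent, and the second has probability at most $C\sigma^\kappa$ by Lemma \ref{glue}(d). The same holds with the indices exchanged. So these configurations contribute at most $C\sigma^\kappa X(s_{j+1})$.

\emph{Separated configurations.} Pick $z_i$ within distance $t$ of $y_i$, from a fixed net of at most $C(r/\eta)^2$ points on the sphere of radius $\rho$. We bound the contribution of one pair $(z_1,z_2)$. We have $|z_1-z_2|>0.8\eta$. Let $\n$ be the direction of $z_1-z_2$. The plane $\n^\perp$ bisects $[z_1,z_2]$, so $B(z_i,\eta/3)\subset H_i$. Define
\[
\Omega_i:=B(z_i,\eta/3)\cup(H_i\cap V\cap Q),\qquad D_i:=\Omega_i\cup(V^c\setminus\Omega_{3-i}).
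\]
Then $\Omega_i\cap D_{3-i}=\emptyset$. Our configurations satisfy $N$, and $O_i\lr B(z_i,t)$ in $D_i$ for $i=1,2$.

Join $z_i$ to $br\n_i$ by a polygonal route. For outer sources, use the straight segment. For inner sources, go through $2z_i+r\n_i$. In both cases the route has length at most $10r$, and at arc length $v$ the ball of radius $c_0(\eta+v)$ around it lies in $\Omega_i$. For $v\le\eta/6$ this follows from $B(z_i,\eta/3)\subset\Omega_i$. For larger $v$ it follows from these elementary bounds.
\begin{itemize}
\item At fraction $u$ of the first segment, the distances to $\n^\perp$ and to the sphere are at least $ur/2$, while $v\le3ur$.
\item On the second segment, if there is one, both distances are at least $r/2$.
\item The whole route lies in $\{r/\sqrt5\le|x|\le6r\}$.
\end{itemize}
Hence a chain with at most $C\log(r/\eta)$ steps leads from $B(z_i,t)$ to $B(br\n_i,c_1r)$ and fits in $\Omega_i$.

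Apply Lemma \ref{corridor}(i) to the first cluster and then to the second. Since $D_i\subset V_0^c\cup(H_i\cap Q)$, the resulting event implies $\Sep(\n)$. Summing over $(z_1,z_2)$, the separated configurations contribute at most $(r/\eta)^kS$, where $k$ does not depend on $\sigma$ or $j$.

\emph{Iteration.} Choose $\sigma$ so that $C\sigma^\kappa\le2^{-k-M}$. We have shown that
\[
X(s_j)\le2^{-k-M}X(s_{j+1})+(2/\sigma)^k2^{jk}S
\]
whenever $t\ge10$. Iterate up to the first $j$ for which $t<10$. For this $j$ we have $2^{-j}\le C/(\sigma r)$, which proves the lemma.
\end{proof}

\begin{corollary}\label{out}
Let $r\ge r_0$.
\begin{enumerate}
\item[(a)] Let $G$ be a ball of radius at least $8r$ with $e$ removed, and let the sources be the ends of $e$. Then $P(\Sep(\n))\ge cP(\cA(e,6r))$ for some $\n$.
\item[(b)] Fix $K\ge30$. There are $\n$, and sites $x_1,x_2$ within distance $1$ of $\pm Kr\n$, such that
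\[
P\big(e\text{ is pivotal for }\{x_1\lr x_2\tin B(2Kr)\}\big)\ge c(K)\,\pi(r)^2P(\cA(e,6r)).
\]
\item[(c)] $P(\cA(e,2s))\ge cP(\cA(e,s))$ for $1\le s\le6r$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) The connections in $X(0)$ use only bonds inside $B(3r)$. So \eqref{seal} with $H=\Bl(0,3r)$ gives $X(0)\ge cP(\cA(e,6r))$.

To absorb the remainder in Lemma \ref{sep}, it suffices to show that $\max_\n P(\Sep(\n))\ge cr^{-M}$ for some $M$. Take $\n$ along $e$. With probability at least $c$, the clusters of the two ends of $e$ are straight segments of length $80K_2$ pointing away from each other. Put $D_i:=H_i\cap B(8r)$ and $\Omega_i:=D_i\setminus O_i$. Apply Lemma \ref{corridor}(i) twice, along the axis, with radii proportional to the distance from $e$. The chains have at most $C\log r$ steps, which gives the bound.

(b) Start from (a), and enlarge the two domains to $B(2r)\cup H_i$. Apply Lemma \ref{corridor}(ii) twice, taking for $\Omega$ the $r$-neighborhood of the segment $[6r\n_i,Kr\n_i]$.

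(c) For $K=30$, the event in (b) implies $\cA(e,12r)$ and, independently of it and of each other, arms of length $r$ at $x_1$ and $x_2$. By \eqref{R1}, $P(\cA(e,12r))\ge cP(\cA(e,6r))$. The same holds with $r$ replaced by any radius in $[r_0,r]$, and bounded radii are covered by finite energy.
\end{proof}

For a set $V$ disjoint from the sources, define
\[
\Piv(V):=\{O_1\lr V,\ O_2\lr V,\ O_1\nlr O_2\tin G\setminus V\}.
\]
This event increases with $V$ and does not depend on the bonds inside $V$. Put $K_3:=401K_2$. The following is our main estimate.

\begin{proposition}\label{box}
Let $r\ge2$ and $x\in\mathbb R^3$. Suppose that $G$ contains all bonds inside $B(x,K_3r)$, and that $O_1,O_2$ avoid this ball. Then
\[
P\big(\Piv(B(x,r))\big)\sum_{e\subset B(x,r)}P(\cA(e,6r))\le C\sum_{f\subset B(x,K_3r)}P(f\text{ is pivotal for }O_1\lr O_2).
\]
\end{proposition}

\begin{proof}
Let $I$ be the sum on the right. Fix $e\subset B(x,r)$, place the origin at its midpoint, and put $R:=200r$. Let $X$ and $\Sep'$ denote the objects of Lemma \ref{sep} for the outer sources $O_1,O_2$ at scale $R$. Since $B(x,r)\subset B(R/4)$, \eqref{seal} with $H=\Bl(0,R/4)$ gives
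\begin{equation}\label{b1}
P\big(\Piv(B(x,r))\big)\le CX(0).
\end{equation}

We first bound the remainder $X(R)$. Condition on the bonds not inside $B(2K_2R)$. Let $q$ be the conditional probability of $O_1\lr O_2$, and $h_i$ that of $O_i\lr B(2R)$. On the event defining $X(R)$, these last two connections occur disjointly. By the Harris and BK inequalities, that event has conditional probability at most $h_1h_2(1-q)$. Lemma \ref{glue}(c) gives $h_1h_2\le Cq$. The Poincar\'e inequality for product measures now yields
\begin{equation}\label{b2}
X(R)\le CE[q(1-q)]\le CI .
\end{equation}
As $X(0)\le X(R)$, this proves the proposition for $r<r_0$. For $r\ge r_0$, Lemma \ref{sep} with $M=3$ gives a direction $\n'$ such that
\begin{equation}\label{b3}
P\big(\Piv(B(x,r))\big)\le CP(\Sep'(\n'))+Cr^{-3}I .
\end{equation}

Let $\Sep(\n)$ be the event of Corollary \ref{out}(a) in the graph $B(20r)$ with $e$ removed. Name the ends $e_1,e_2$ of $e$ so that $\n\cdot\n'\ge0$, where $e_i$ is the source sent in direction $\n_i$. We claim that
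\begin{equation}\label{b4}
P(e\text{ is pivotal for }O_1\lr O_2)\ge cP(\Sep(\n))P(\Sep'(\n')).
\end{equation}

Remove $e$ from $G$. In $\Sep'(\n')$, weaken the requirement $N$ to $O_1\nlr O_2$ in $G\setminus B(20r)$. The resulting event is independent of $\Sep(\n)$. The four required connections use only bonds inside $B(8r)$ or inside $B(50r)^c$. By \eqref{seal}, we can add the events $\Bl(0,10r)$ and $\Bl(0,20r)$ at a constant cost. Then the clusters of $e_1,e_2$ stay in $B(20r)$, and those of $O_1,O_2$ stay outside it. In particular, $O_1\cup\{e_1\}$ is not connected to $O_2\cup\{e_2\}$. We take these two sets as the new sources.

Let $\Omega_1$ be the $r$-neighborhood of the polygonal route
\[
6r\n\ \to\ 30r\n\ \to\ 30r\n'\ \to\ 100r\n',
\]
and let $\Omega_2$ be that of the opposite route. These sets lie on opposite sides of the plane $(\n+\n')^\perp$. Let $D_i$ be the union of $\Omega_i$ with the domains of the connections from $e_i$ and from $O_i$. The middle segment of the route stays at distance between $21r$ and $30r$ from the origin, so $\Omega_i\cap D_{3-i}=\emptyset$.

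A chain of bounded length from $B(6r\n_i,c_1r)$ to $B(100r\n_i',c_1R)$ fits in $\Omega_i$. Two applications of Lemma \ref{corridor}(iii) connect $e_1$ to $O_1$ and $e_2$ to $O_2$, while keeping the two clusters disjoint. Then $e$ is pivotal, and \eqref{b4} follows.

By \eqref{b3}, \eqref{b4} and Corollary \ref{out}(a),
\[
P\big(\Piv(B(x,r))\big)P(\cA(e,6r))\le CP(e\text{ is pivotal for }O_1\lr O_2)+Cr^{-3}I .
\]
Summing over $e\subset B(x,r)$ completes the proof.
\end{proof}

We call $(\eps,n)$ \textbf{stable}, with constants $(A,A')$, if it is $A$-regular and
\begin{equation}\tag{R3}\label{R3}
\pi_2(r)/A'\le P(\cA(e,r))\le A'\pi_2(r)\qquad\text{for all }P\in\cM_\eps,\text{ all }e,\text{ and }1\le r\le n .
\end{equation}
Every $(0,n)$ is stable. By Corollary \ref{out}(c) and monotonicity, $\pi_2(2r)\asymp\pi_2(r)$. Together with Lemma \ref{double}, the same corollary shows that stability at $n$ implies stability at any fixed multiple of $n$, with larger constants. Put
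\[
\Delta(r):=r^3\pi_2(r),\qquad\Sigma(r):=\sum_{1\le2^j\le r}\Delta(2^j).
\]
When $(\eps,r)$ is stable, Proposition \ref{box} reads
\begin{equation}\label{boxs}
\Delta(r)\,P\big(\Piv(B(x,r))\big)\le C\sum_{f\subset B(x,K_3r)}P(f\text{ is pivotal for }O_1\lr O_2).
\end{equation}

\begin{proposition}\label{men}
Let $r\ge10$ be an integer, let $(\eps,r)$ be stable, and let $|p-p_c|\le\eps$. Put
\[
u_0:=1,\qquad u_j(p):=\pi_p(jr)/\pi(r)\quad(j\ge1),\qquad S_k:=\sum_{j<k}u_j .
\]
There is an absolute $k_0$ such that, for all $k\ge k_0$ and $R\ge kr$,
\[
\sum_{f\subset B(kr)}P_p\big(f\text{ is pivotal for }0\lr B(R)^c\big)\ge c\,\Delta(r)\,\frac{k}{S_k}\,\pi_p(R).
\]
\end{proposition}

\begin{proof}
Let $K:=\lceil2K_3\rceil+5$ and $k_0:=4K$. We apply \eqref{osss} to
\[
F:=\{0\lr B(R)^c\}\ \subset\ F':=\{B(Kr)\lr B((k-K)r)^c\}.
\]
Since $\Bl(0,Kr)$ excludes $F'$, the covariance is at least $c\pi_p(R)$.

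For $x\in r\Z^3$, let block $x$ consist of the bonds whose lower end lies in $x+[0,r)^3$. These bonds are inside $B(x,2r)$. Call a bond relevant if it has an end in $B((k-K)r)$ and is not inside $B(Kr)$. Choose an integer $j\in[K,k-K]$ uniformly. Reveal the blocks containing a bond with exactly one end in $B(jr)$. Then explore, block by block, the open clusters of these bonds in the graph of relevant bonds. This decides $F'$.

Suppose the distance from $x$ to the sphere of radius $jr$ lies in $[ir,(i+1)r)$, with $i\ge6$. Then block $x$ is revealed only if $B(x,2r)\lr B(x,(i-1)r)^c$. By Lemma \ref{glue}(d), this has probability at most $Cu_{i-1}$. Averaging over $j$ gives $\delta_x\le CS_k/k$.

Only blocks containing relevant bonds are revealed. For each of them, $B(x,2K_3r)$ lies in $B(kr)\setminus\{0\}$. Resampling block $x$ can change $\mathbf 1_F$ only on $\Piv(B(x,2r))$, with sources $\{0\}$ and $B(R)^c$. Apply \eqref{boxs} with radius $2r$ and sum over $x$. Each bond $f$ is counted a bounded number of times, and the proposition follows.
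\end{proof}

We also need an upper bound. If $(\eps,s)$ is stable and $P\in\cM_\eps$, then
\begin{equation}\label{up}
\sum_{f\subset B(s)}P\big(f\text{ is pivotal for }0\lr B(8s)^c\big)\le C\pi(s)\Sigma(s).
\end{equation}
Indeed, let $f$ be at distance $\rho\ge10$ from $0$. If $f$ is pivotal, then the three independent events
\[
0\lr B(\rho/4)^c,\qquad\cA(f,\rho/4),\qquad B(2\rho)\lr B(8s)^c
\]
occur. By \eqref{R1}, \eqref{R3} and Lemma \ref{glue}(d), this has probability at most $C\pi(s)\pi_2(\rho)$. Each remaining bond is pivotal with probability at most $CP(0\lr B(8s)^c)\le C\pi(s)$.

\begin{corollary}\label{growth}
For $1\le r\le n$, we have $\Sigma(n)\le C\Delta(n)$ and $\Delta(r)\le C(r/n)^\kappa\Delta(n)$.
\end{corollary}

\begin{proof}
At $p=p_c$, \eqref{arm} gives $S_k\le Ck^{1-\kappa}$. Compare Proposition \ref{men}, for $k=\lfloor n/r\rfloor$ and $R=8n$, with \eqref{up}. We obtain $\Delta(r)\le C(r/n)^\kappa\Sigma(n)$. The values of $r$ not covered by the proposition follow from $\Delta(2r)\asymp\Delta(r)$.

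Summing over dyadic $r\le n/K$ shows that $\Sigma(n/K)\le\Sigma(n)/2$ for a large constant $K$. Hence $\Sigma(n)\le2\sum_{n/K<2^j\le n}\Delta(2^j)\le C\Delta(n)$.
\end{proof}

\begin{proposition}\label{stab}
There are absolute constants $A,A',c_*$ such that $(\eps,n)$ is stable with constants $(A,A')$ whenever $\eps\le\eps_0$ and $\eps\Delta(n)\le c_*$.
\end{proposition}

\begin{proof}
For large $A,A'$, every $(\eps,1)$ is stable by finite energy. By induction and Corollary \ref{growth}, it suffices to prove the following. One can choose $A$, then $A'$, then $c'>0$, so that stability of $(\eps,n)$ and $\eps\Delta(n)\le c'$ imply stability of $(\eps,2n)$ with the same constants.

So assume that $(\eps,n)$ is stable. Then stability holds up to any fixed multiple of $n$ with worse constants. We write $C'$ for constants depending on $A$ and $A'$. Radii below an absolute constant are handled by finite energy.

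Given $P\in\cM_\eps$ and a ball $B$, let $P^1$ agree with $P$ on the bonds inside $B$ and be critical elsewhere. Let $P^v$, $0\le v\le1$, interpolate the parameters linearly between $P^0:=P_{p_c}$ and $P^1$. For any event $F$ depending on finitely many bonds,
\begin{equation}\label{russo}
|P^1(F)-P^0(F)|\le\eps\sup_v\sum_{f\subset B}P^v(f\text{ is pivotal for }F).
\end{equation}

\emph{Proof of \eqref{R1}.} Let $r\le2n$. Take $P=P_{p_c+\eps}$, $B=B(2r)$ and $F=\{0\lr B(16r)^c\}$. By \eqref{russo}, \eqref{up} and Corollary \ref{growth},
\[
P^1(F)\le(1+C'\eps\Delta(n))\pi(r).
\]
By Lemma \ref{glue}(a) at $p_c$, every path from $0$ to $B(r)^c$ is connected to $B(16r)^c$ with probability bounded below by an absolute constant. Since $P^1$ dominates $P_{p_c}$, \eqref{feng} gives $\pi_{p_c+\eps}(r)\le CP^1(F)$ with $C$ absolute. So \eqref{R1} holds with an absolute constant, provided $C'\eps\Delta(n)\le1$.

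\emph{Proof of \eqref{R2}.} Let $r:=|x|\le2n$. Take $P=P_{p_c-\eps}$, $B=B(K_1r)$ and $F=\{0\lr x\tin B(2K_1r)\}$. Let $f\subset B$ be at distance $\rho$ from $\{0,x\}$.

If $\rho\le r/8$, we argue as for \eqref{up}, with one more independent arm at the other endpoint. This bounds the probability that $f$ is pivotal by $C'\pi(r)^2\pi_2(\max\{\rho,1\})$. If $\rho>r/8$, pivotality implies $\cA(f,r/32)$ and arms of length $r/32$ at $0$ and $x$. These have joint probability at most $C'\pi(r)^2\pi_2(r)$. Therefore
\[
P^1(F)\ge P_{p_c}(F)-C'\eps\Delta(n)\pi(r)^2 .
\]
If $F$ occurs but $0\nlr x$ in $B$, then $0$ and $x$ are joined to $B^c$ by disjoint paths. This has probability at most $\pi((K_1-1)r)^2$. By \eqref{two} and the choice of $K_1$, \eqref{R2} holds with an absolute constant when $\eps\Delta(n)$ is small. We now fix $A$.

\emph{Proof of \eqref{R3}.} Fix $P\in\cM_\eps$, a bond $e$, and $r\geq r_0$ with $6r\le2n$. Take $B=B(e,12r)$ and $K=24K_3+100$. For sites $x_1,x_2$ within distance $1$ of two opposite points of the sphere of radius $Kr$ about $e$, let
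\[
F:=\big\{e\text{ is pivotal for }\{x_1\lr x_2\tin B(e,2Kr)\}\big\}.
\]
We claim that, for all such $x_1,x_2$,
\begin{equation}\label{diff}
|P^1(F)-P^0(F)|\le C'\eps\Delta(n)\,\pi(r)^2\pi_2(r).
\end{equation}

A bond inside $B(e,24K_3r)$ is pivotal for $x_1\lr x_2$ with $P^v$-probability at most $C'\pi(r)^2\pi_2(r)$, because this requires two arms at that bond and one arm at each $x_i$. By \eqref{boxs}, for $10\le\rho\le12r$,
\[
P^v\big(\Piv(B(e,2\rho))\big)\le C'\pi(r)^2\pi_2(r)/\pi_2(\rho).
\]

Let $f\subset B$ be at distance $\rho\ge10$ from $e$ and pivotal for $F$. Then $e$ is pivotal for $x_1\lr x_2$ for some state of $f$, and $f$ is pivotal for $x_1\lr x_2$ for some state of $e$. So the three independent events
\[
\cA(e,\rho/4),\qquad\cA(f,\rho/4),\qquad\Piv(B(e,2\rho))
\]
occur. This has probability at most $C'\pi_2(\rho)\pi(r)^2\pi_2(r)$. Each bond closer to $e$ is pivotal for $F$ with probability at most $CP^v(F)$. Summing over $f$, and using \eqref{russo} and Corollary \ref{growth}, we obtain \eqref{diff}.

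For $v\in\{0,1\}$ and all $x_1,x_2$, we have
\[
P^v(F)\le C\pi(r)^2P^v(\cA(e,6r)).
\]
By Corollary \ref{out}(b), for each $v$ some choice of $x_1,x_2$ satisfies the reverse inequality up to a constant. The constants in both inequalities depend only on $A$. Note that $P^1(\cA(e,6r))=P(\cA(e,6r))$.

The choice made for $v=1$, together with \eqref{diff}, gives
\[
P(\cA(e,6r))\le\big(C(A)+C'\eps\Delta(n)\big)\pi_2(6r).
\]
The choice made for $v=0$ gives
\[
P(\cA(e,6r))\ge\big(c(A)-C'\eps\Delta(n)\big)\pi_2(6r).
\]
Choose $A'$ large in terms of $A$, and then $c'$ small.
\end{proof}

\section{Proof of the theorems}

Fix $0<\eps\le\eps_0$. By Corollary \ref{growth}, $L=L(p_c\pm\eps)$ is finite. If $L\ge2$, its minimality gives $1\le\eps\Delta(L)\le8$. By Corollary \ref{growth} and Proposition \ref{stab}, $(\eps,\max\{1,cL\})$ is stable for a small absolute $c$. Put $r:=\max\{L,10\}$. It follows that
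\begin{equation}\label{key}
(\eps,r)\text{ is stable with absolute constants},\qquad\text{and}\qquad\eps\Delta(r)\ge c .
\end{equation}
From now on all constants are absolute. Proposition \ref{men} with $R=kr$ and Russo's formula give
\begin{equation}\label{ode}
\frac{d}{dp}u_k(p)\ge\frac c\eps\,\frac{k}{S_k(p)}\,u_k(p),\qquad k\ge k_0,\quad|p-p_c|\le\eps .
\end{equation}

\begin{proof}[Proof of Theorem \ref{th2}]
The statement about $\pi_p$ and $\cA$ follows from \eqref{key}. The lower bound on $\pi_p$ comes from \eqref{R2}, since $P_p(0\lr x)\le\pi_p(|x|/3)^2$ for $|x|\ge6$.

\emph{The supercritical side.} By \eqref{R1}, $\theta(p_c+\eps)\le C\pi(L)$. For the converse we sum \eqref{ode} as in \cite{DRT}. For $p\in[p_c,p_c+\eps]$, \eqref{arm} gives $S_{m+1}\ge cm^{1-a}$, and \eqref{R1} gives $S_{k_0}\le C$. Since $u_k/S_k\ge\log(S_{k+1}/S_k)$,
\[
\frac d{dp}\sum_{k=k_0}^m\frac{u_k}{k}\ge\frac c\eps\log\frac{S_{m+1}}{S_{k_0}}\ge\frac c\eps\big((1-a)\log m-C\big).
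\]
Integrate over $[p_c,p_c+\eps]$, divide by $\log m$, and let $m\to\infty$. As $u_k(p)\to\theta(p)/\pi(r)$, we obtain
\begin{equation}\label{theta}
\theta(p_c+\eps)\ge c\pi(r).
\end{equation}

\emph{The subcritical side.} For $p\le p_c$ we have $S_k\le Ck^{1-\kappa}$ and $u_k\le C$. Integrate \eqref{ode} over $[p_c-\eps,p_c]$. For $p:=p_c-\eps$ this gives
\begin{equation}\label{stretch}
\pi_p(kr)\le C\pi(r)\exp(-ck^\kappa),\qquad k\ge1 .
\end{equation}
Sum the bound $P_p(0\lr x)\le\pi_p(|x|/3)^2$ over $x$, using \eqref{arm} for $|x|\le3r$ and \eqref{stretch} beyond. We get $\chi(p)\le Cr^3\pi(r)^2$. The reverse inequality follows from \eqref{R2}.

For the correlation length, take a chain of balls of radius $r$ along the first axis. As in Lemma \ref{double}, we get $P_p(0\lr ne_1)\ge c\pi(r)^2c^{n/r}$ for large $n$. Hence $\xi(p)\ge cr$.

For the converse, let $R:=Kr$ with $K$ an even integer. Cover $B(R)$ by at most $CK^3$ balls of radius $r$. By Lemma \ref{glue}(d) and \eqref{stretch},
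\[
w:=P_p(B(R)\lr B(2R)^c)\le CK^3\exp(-cK^\kappa).
\]
Fix $K$ so large that $2\cdot9^3\sqrt w\le e^{-1}$.

A self-avoiding path from $0$ to $B(n)^c$ begins with $m:=\lfloor n/(4R)\rfloor$ consecutive segments, the $i$th going from $B(x_i,R)$ to $B(x_i,2R)^c$. Here $x_1=0$, $x_i\in R\Z^3$ and $|x_{i+1}-x_i|\le4R$. So there are at most $9^{3m}$ possible sequences $(x_i)$. If the path has time at most $m/2$, then at least $m/2$ of the segments are open. By the BK inequality,
\begin{equation}\label{peierls}
P_p\big(T(0,B(n)^c)\le m/2\big)\le(2\cdot9^3)^mw^{m/2}\le e^{-m}.
\end{equation}
In particular $\pi_p(n)\le e^{-m}$, so $\xi(p)\le4Kr$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Let $p=p_c\pm\eps$. It suffices to prove the bounds on $E_pb_{0,n}$. The statement about $\mu(p)$ then follows by dividing by $n$, letting $n\to\infty$, and using Theorem \ref{th2}.

\emph{Lower bounds.} Clearly $E_pb_{0,n}\ge c$. Each event $\Bl(0,4^j)$ with $2\cdot4^j<n$ forces a closed bond on every path to $\{x_1\ge n\}$, and these bonds are distinct. By Lemma \ref{glue}(d), these events have probability at least $c$ for all $j$ when $p<p_c$, and for $4^j\le r$ when $p>p_c$. This gives the logarithmic terms. For $p<p_c$, the linear term comes from \eqref{peierls}.

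\emph{Upper bounds.} Let $\cB_k:=\{x:T(0,x)\le k\}$. If $\cB_k$ is finite, then, given $\cB_0,\dots,\cB_k$, the bonds with no end in $\cB_k$ keep their product law. After its last visit to $\cB_k$, a path uses just one bond with an end in $\cB_k$. Consequently $\cB_{k+1}$ stochastically contains the cluster of $\cB_k$ in an independent configuration.

If $\cB_k$ is infinite, it contains the infinite open cluster, which almost surely meets every half-space. In that case $b_{0,n}\le k$.

Suppose $\cB_k$ is finite. Let $y\in\cB_k$ have maximal first coordinate $h_k$, and note that $h_k\ge k$. For $k\ge10$, put $t:=\min\{h_k,r\}$. The set $\cB_k$ is connected and contains $0$ and $y$, so it contains a $(y,t)$-set. Apply Lemma \ref{glue}(b) to this set and to the segment from $y+te_1$ to $y+2te_1$. With conditional probability at least $c$,
\[
h_{k+1}\ge h_k+\min\{h_k,r\}.
\]
After at most $C(\log(1+\min\{n,r\})+n/r)$ such successes, we have $h_k\ge n$. Each success takes a bounded expected number of steps. This proves the upper bound for $p<p_c$, and for $p>p_c$ when $n\le r$.

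Finally, let $p>p_c$ and $n>r$. Once $h_k\ge r$, Lemma \ref{glue}(a) and \eqref{theta} show that each further step makes $\cB_{k+1}$ infinite with conditional probability at least $c$. Hence $E_pb_{0,n}\le C\log(1+r)$, as required.
\end{proof}

\end{document}
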